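\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\SM}{\mathcal{S}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sump}{\sideset{}{'}\sum}

\begin{document}

\title[Prime tuples of curvatures]{Prime Tuples of Curvatures in Integral Apollonian and Apollonian 3-Circle Packings}
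\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study simultaneous prime values of curvatures in integral Apollonian and Apollonian 3-circle packings. Among any $k$ admissible curvature forms, $\gg\log k$ are simultaneously prime on a Zariski dense set of circles. It follows that, for every $m$, the prime tuples conjecture of Bourgain, Gamburd and Sarnak holds for a positive proportion of the $m$-tuples of such forms. The proof uses no spectral gap.
\end{abstract}

\maketitle

\section{Introduction}

An Apollonian packing grows from three mutually tangent circles by placing one new circle in every curvilinear triangle, over and over. Placing three circles at each step gives an Apollonian 3-circle packing \cite{GM}. Packings of both kinds can be \emph{integral}, meaning that all curvatures are integers, and an integral packing is \emph{primitive} if these integers have no common factor. The curvatures are the values of linear forms on orbits of a thin group. One wants to know which integers occur, and which patterns of primes. The background is as follows.

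\medskip
(1) \emph{Reduction theorems}: The congruence obstructions are decided modulo $24$ for Apollonian packings (Fuchs \cite{Fu}) and modulo $8$ for 3-circle packings (Zhang \cite{Zh}).

\medskip
(2) \emph{Density one theorems}: Almost every integer that passes these obstructions is a curvature (Bourgain--Kontorovich \cite{BK}, Zhang \cite{Zh}, Fuchs--Stange--Zhang \cite{FSZ}). There can be infinitely many exceptions \cite{HKRS}.

\medskip
(3) \emph{Primes and twin primes}: Sarnak \cite{Sa} found infinitely many circles of prime curvature tangent to a given one, using a theorem of Iwaniec \cite{Iw}. See also \cite{Bo,FFH}. This method produces one prime at a time, while the earlier circles are held fixed.

\medskip
(4) \emph{The affine sieve}: Bourgain, Gamburd and Sarnak \cite{BGS} developed a sieve that finds almost prime values of polynomials on thin orbits. They conjectured an analogue for orbits of the Hardy--Littlewood prime tuples conjecture. Upper bounds for the numbers of prime and twin prime circles are due to Kontorovich and Oh \cite{KO}.

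\medskip
(5) \emph{Prime tuples in $\ZZ$}: By the theorem of Maynard and Tao \cite{May}, the Hardy--Littlewood conjecture, in its qualitative form, holds for a positive proportion of $m$-tuples.

\medskip
In this paper we prove the analogue of (5) for both Apollonian groups. Fix one of the two kinds of packing. A \emph{configuration} consists of four mutually tangent circles in the Apollonian case, and of six circles with the tangencies of an octahedron in the 3-circle case. Configurations are labelled. The curvatures of a configuration are recorded by a column vector of length four, on which the Apollonian group, or the Apollonian 3-group, $\Aa\subset GL_4(\ZZ)$ acts (see \S2.1).

By a \emph{root} we mean the vector $\br$ of any configuration in a bounded primitive integral packing. By an \emph{address} we mean a row vector in the orbit
\[
\OO=\be_1\Aa,\qquad \be_1=(1,0,0,0).
\]
The addresses label the images of the first circle of a configuration under the reflection group of the packing. In the packing with root $\br$, the circle with address $\bw$ has curvature $\bw\br$. So every root is a linear form on $\OO$. If $\br,\br'$ belong to the same packing, and $g$ is the symmetry taking the first configuration to the second, then $\bw\br$ and $\bw\br'$ are the curvatures of a circle $C$ and of $gC$.

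The Zariski closure of $\OO$ is an irreducible quadric $V$ of dimension three. We call distinct roots $\br_1,\dots,\br_k$ \emph{admissible} if for every $q\geq1$ there is an address $\bw$ with $(\bw\br_1)\cdots(\bw\br_k)$ coprime to $q$. In this setting the prediction of \cite{BGS} reads as follows.

\begin{conj}[Prime Tuples Conjecture]\label{conj}
If $\br_1,\dots,\br_m$ are admissible, then the addresses $\bw$ for which $\bw\br_1,\dots,\bw\br_m$ are all prime are Zariski dense in $V$.
\end{conj}

We know of no earlier proof of a case with $m\geq2$. Our main result is the following.

\begin{thm}[Prime Tuples Theorem]\label{mainthm}
There is an absolute constant $C$ such that, if $m\geq1$, $k\geq e^{Cm}$ and $\br_1,\dots,\br_k$ are admissible, then the addresses $\bw$ for which at least $m$ of the curvatures $\bw\br_1,\dots,\bw\br_k$ are prime are Zariski dense in $V$.
\end{thm}

\begin{thm}[Positive Proportion Theorem]\label{proportion}
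For every $m$ there is $c_m>0$ such that, in any sufficiently large finite set of roots with odd first entry, a proportion at least $c_m$ of the $m$-element subsets satisfy the conclusion of Conjecture \ref{conj}.
\end{thm}

\begin{cor}\label{sym}
Let $\mathcal P$ be a bounded primitive integral packing of either kind, and let $m\geq1$. There are symmetries $g_1,\dots,g_m$ of $\mathcal P$ such that, for infinitely many circles $C$ of $\mathcal P$, the curvatures of $g_1C,\dots,g_mC$ are $m$ distinct primes.
\end{cor}

Thus arbitrarily many fixed linear forms can be simultaneously prime on a thin orbit of dimension three. As in \cite{May}, we cannot say which $m$ of the $k$ forms succeed. The circles $g_iC$ are not claimed to be tangent. We do not settle the existence of prime Descartes quadruples, nor the corrected local-global conjecture of \cite{HKRS}.

Maynard's theorem cannot be applied along a line in $\OO$. Indeed, an infinite arithmetic progression of addresses would give circles of radius $\asymp1/n$ with consecutive centres $O(1/n^2)$ apart, and these would overlap. We use Sarnak's two-variable families instead. On them the $k$ curvatures become shifted binary quadratic forms $f_i(x,y)-b_i$. These polynomials are absolutely irreducible, so the number field version \cite{CHL} of Maynard's theorem does not apply either. We must count the prime values of one of them against a sieve weight built from all $k$, and the level of the weight must be a power of the size with an exponent independent of $k$.

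Following \cite{Bo,BK,Zh}, we average over a small family of forms and use the circle method with Kloosterman sums. Two features let us carry the sieve weight through. First, the major arcs extend far beyond both the level of the weight and the discriminants of the forms. Polynomial losses in these quantities are then harmless on the minor arcs, and the only global fact needed about the thin group is that its growth exponent exceeds $1$. Second, since the weight is non-negative, no Dirichlet character has a larger singular series than the trivial one. Gallagher's prime number theorem \cite{Ga} then handles the long major arcs for each form separately. This takes the place of the spectral gap in \cite{BK,Zh} and of the Bombieri--Vinogradov theorem in \cite{May}.

\medskip
\noindent\textbf{Plan for the paper}: In \S2.1 we describe the shifted forms and choose our family. In \S2.2 we study the forms modulo primes, and in \S2.3 we compute the local averages of the sieve weight. The circle method is set up in \S3.1. The major arcs are treated in \S3.2 and the minor arcs in \S3.3 and \S3.4. The results above are deduced in \S3.5.

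\medskip
\noindent\textbf{Notation}: We put $e(x)=e^{2\pi ix}$ and $e_q(x)=e(x/q)$. The letter $p$ denotes a prime, and $\vartheta(n)$ is $\log n$ if $n$ is prime and $0$ otherwise. A primed sum runs over reduced residues. We write $n\mid E^\infty$ if every prime factor of $n$ divides $E$. The number $\epsilon>0$ is arbitrarily small. Unless they are called absolute, implied constants may depend on $\epsilon$, on the roots, on the modulus $D$ below, and on the fixed smooth functions.

\section{Local Property}

\subsection{The Groups and Their Shifted Forms}
Write $\bv=(a,b,c,d)^T$. In the Apollonian case the entries are the curvatures of the four circles, and
\[
2(a^2+b^2+c^2+d^2)=(a+b+c+d)^2.
\]
The group $\Aa$ is generated by $S_1,\dots,S_4$, where $S_j$ replaces the $j$th entry by twice the sum of the other three minus itself \cite{GLMWY}. We put
\[
f_\bv(x,y)=(a+b)x^2+(a+b+c-d)xy+(b+c)y^2,\qquad \Delta=4.
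\]
In the 3-circle case $a,b,c$ are the curvatures of three mutually tangent circles, the opposite circles have curvatures $2d-a$, $2d-b$, $2d-c$, and
\[
d^2-2d(a+b+c)+a^2+b^2+c^2=0.
\]
Here $\Aa$ is generated by the eight reflections $S_{123},\dots,S_{1'2'3'}$ of \cite[\S2.1]{Zh}, and we put
\[
f_\bv(x,y)=(a+b)x^2+2(c-d)xy+(b-a+2d)y^2,\qquad \Delta=8.
\]

In both cases the Zariski closure of any finite index subgroup of $\Aa$ contains the special orthogonal group of the displayed equation. So the orbit of an address under such a subgroup is Zariski dense in $V$. Let $F_\bv=f_\bv-b$, and define the row vector $\bw(x,y)$ by
\[
\bw(x,y)\bv=F_\bv(x,y).
\]
Its entries are integer polynomials, and $\bw(1,0)=\be_1$. The next lemma is essentially contained in \cite{Sa} and \cite{Zh}.

\begin{lem}\label{forms}
Let $\bv$ be a root.
\begin{enumerate}
\item The form $f_\bv$ has discriminant $-\Delta b^2$, and its content divides $16$.
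\item For each of the substitutions $\sigma:(x,y)\mapsto(x\pm2y,-y),\ (x,\pm2x-y)$ there is $S\in\Aa$, independent of $\bv$ and fixing the second circle, with $f_{S\bv}=f_\bv\circ\sigma$.
\item If $\gcd(x,y)=1$ and $y$ is even, then $\bw(x,y)\in\OO$.
\item If $\gcd(x,y)=1$, then $f_\bv(x,y)$ is $b+\kappa$ or $2(b+\kappa)$, where $\kappa$ is the curvature of a circle tangent to the second circle. The factor, and the combinatorial position of this circle, depend only on $(x,y)$.
\end{enumerate}
\end{lem}

\begin{proof}
The discriminant is computed from the quadratic equation. The linear map taking $\bv$ to the four coefficients of $F_\bv$ has determinant dividing $4$. If $g$ is the content of $f_\bv$, then $g^2\mid\Delta b^2$, so $g\mid4b$, and hence $g$ divides $16\bv$. As $\bv$ is primitive, (1) follows.

Part (2) is a direct computation. In the Apollonian case $S_1,S_3,S_4$ induce $(x,-2x-y)$, $(x+2y,-y)$, $(x,-y)$, and conjugation by $S_4$ gives the other two signs. In the 3-circle case $S_{123},S_{123'},S_{1'23},S_{1'23'}$ induce $(x-2y,-y)$, $(x+2y,-y)$, $(x,2x-y)$, $(x,-2x-y)$.

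The substitutions preserve $(x,y)$ modulo $2$. One of them decreases $|x|+|y|$, unless $xy=0$ or $|x|=|y|$. So every coprime pair can be reduced, up to sign, to $(1,0)$, $(0,1)$ or $(1,\pm1)$, and to $(1,0)$ if $y$ is even. This proves (3). It also reduces (4) to these four pairs, where it is clear from the definition of $f_\bv$.
\end{proof}

Let $\delta$ be the Hausdorff dimension of the residual set. We have $\delta>1$ by \cite{La}. By \cite{KO,OS}, the number of circles of curvature at most $T$ in one orbit of the reflection group of a bounded packing is asymptotic to $cT^\delta$ with $c>0$.

\begin{lem}\label{family}
Fix roots $\br_1,\dots,\br_k$, an integer $D\geq1$ and $\gamma_0\in\Aa$. For all large $T$ there is a finite set $\FF\subset\Aa$ with $|\FF|\gg T^\delta$ such that, for all $\gamma\in\FF$ and all $i$, we have $\gamma\equiv\gamma_0\pmod D$, the second entry of $\gamma\br_i$ is $\asymp T$, and
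\begin{equation}\label{round}
f_{\gamma\br_i}(\bx)\asymp T|\bx|^2\qquad(\bx\in\RR^2).
\end{equation}
Each map $\gamma\mapsto\gamma\br_i$ is $O(1)$-to-one.
\end{lem}

\begin{proof}
The orbit of the second circle of $\br_1$ contains $\gg T^\delta$ circles with curvature $b\in[T,2T]$. For each of them choose $\gamma$ such that it is the second circle of the configuration $\gamma\br_1$. Write $f_{\gamma\br_1}=Ax^2+2Bxy+Cy^2$, and make the choice so that $A+C$ is least. Lemma \ref{forms}(2) gives $|B|\leq\min(A,C)$. Curvatures in the packing are bounded below, so Lemma \ref{forms}(4) shows that $A$, $C$ and $A+C-2|B|$ are at least $T/2$. From
\[
\Delta b^2/4=AC-B^2=(A-|B|)(C-|B|)+|B|(A+C-2|B|)
\]
we get $B\ll T$, and then $A,C\ll T$. As the determinant is $\asymp T^2$, \eqref{round} holds for $\br_1$.

Let $\br$ be any other fixed root. A M\"obius map $M$, possibly orientation reversing, carries the labelled packing of $\br_1$ to that of $\br$. Both are bounded, so $|M'|\asymp1$ on the circles. If two circles touch at $z$, then $M$ divides the sum of their signed curvatures by $|M'(z)|$. By Lemma \ref{forms}(4), $f_{\gamma\br}\asymp f_{\gamma\br_1}$ on coprime pairs, and hence on $\RR^2$, uniformly in $\gamma$.

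Now multiply each $\gamma$ on the right by an element $\gamma'$ of a fixed finite set, so that $\gamma\gamma'\equiv\gamma_0\pmod D$. Let $\FF$ be the set of these products. Taking $\br=\gamma'\br_i$ above gives \eqref{round}, and the discriminant then gives the size of the second entry. Finally, an element of $\Aa$ is determined by the configuration it produces, and a bounded packing has only finitely many circles of bounded curvature. So the stabilizer of a root is finite.
\end{proof}

\subsection{The Forms Modulo Primes}
For $\gamma\in\Aa$ write $F_i=F_{\gamma\br_i}$.

\begin{lem}\label{local}
Let $p$ be odd.
\begin{enumerate}
\item Each $F_i$ has between $p-1$ and $p+1$ zeros in $\mathbb F_p^2$.
\item If $\br_i,\br_j$ are not proportional modulo $p$, then $F_i,F_j$ have at most four common zeros in $\mathbb F_p^2$.
\item If $p>k+1$, there is a non-zero $\bx\in\mathbb F_p^2$ with $F_1(\bx)\cdots F_k(\bx)\neq0$.
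\end{enumerate}
\end{lem}

\begin{proof}
Write $F_i=f-b$ and use Lemma \ref{forms}(1). If $p\nmid b$, then $F_i=0$ is an absolutely irreducible conic with $p\pm1$ points. If $p\mid b$, then $F_i$ is a non-zero multiple of the square of a linear form. This proves (1), and (3) follows because $k(p+1)<p^2-1$. It also shows that $F_i$ and $F_j$ can share a component only if they are proportional. The coefficients of $F_\bv$ determine $\bv$ modulo $p$, so $\br_i,\br_j$ would then be proportional. Now (2) follows from B\'ezout's theorem.
\end{proof}

\begin{lem}\label{admissible}
Distinct roots $\br_1,\dots,\br_k$ are admissible if they have odd first entries and are congruent to one another modulo every prime $p\leq k+1$.
\end{lem}

\begin{proof}
Take $\gamma=1$ and let $q\geq1$. For each odd $p\mid q$ there is a non-zero vector modulo $p$ at which no $F_i$ vanishes. This is Lemma \ref{local}(3), applied to a single polynomial when $p\leq k+1$. Choose a coprime pair $\bx$ that reduces to these vectors, and to $(1,0)$ modulo $2$. Then $\bw(\bx)$ is the required address.
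\end{proof}

\subsection{The Sieve Weight}
From now on $\br_1,\dots,\br_k$ are distinct roots. They are primitive and lie on one half of the cone, so no two are proportional. We fix $D$ and $\gamma_0$ such that
\begin{equation}\label{D}
\parbox{0.84\textwidth}{$D$ is divisible by all primes $p\leq k+1$ and by all primes modulo which two of the $\br_i$ are proportional, and every $\be_1\gamma_0\br_i$ is coprime to $D$.}
\end{equation}

For a real function $\Phi$ supported on the simplex $t_j\geq0$, $t_1+\dots+t_k\leq1$, put
\[
I=\int\Phi^2\,dt_1\cdots dt_k,\qquad J_i=\int\Big(\int\Phi\,dt_i\Big)^2\prod_{j\neq i}dt_j.
\]
Maynard \cite[Proposition 4.3]{May} showed that for large $k$ there is such a $\Phi$ with
\begin{equation}\label{maynard}
J_1+\dots+J_k>(\log k-2\log\log k-2)\,I>0.
\end{equation}
By approximation in $L^2$, we may take $\Phi$ smooth and supported in the interior of the simplex. Fix a real $G\in C_c^\infty(\RR^{k+1})$ which on $[0,\infty)^{k+1}$ is given by
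\[
G(t_0,\dots,t_k)=\omega(t_0)\int_{t_1}^\infty\!\!\cdots\!\int_{t_k}^\infty\Phi .
\]
Here $\omega$ is smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $\gamma\equiv\gamma_0\pmod D$ and large $R$, define
\[
W_\gamma(\bx)=\mathbf 1_{\bx\equiv(1,0)\,(D)}\Bigg(\sum_{\substack{d_0\mid\bx\\ d_j\mid F_j(\bx)\ (1\leq j\leq k)}}\mu(d_0)\cdots\mu(d_k)\,G\Big(\frac{\log d_0}{\log R},\dots,\frac{\log d_k}{\log R}\Big)\Bigg)^2.
\]
This is the Maynard--Tao weight with one extra variable $d_0$. The extra variable ensures that
\begin{equation}\label{gcd}
W_\gamma(x,y)=0\quad\text{if}\quad1<\gcd(x,y)\leq R^{1/2}.
\end{equation}
The function $W_\gamma$ is periodic, so it extends to $\widehat\ZZ^2$. Using the Haar probability measure, put
\[
\sigma_0(\gamma)=\int W_\gamma,\qquad
\sigma_i(\gamma)=\lim_{M}\frac{M}{\varphi(M)}\int W_\gamma\,\mathbf 1_{(F_i,M)=1}\quad(1\leq i\leq k),
\]
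where $M$ tends to infinity through the factorials.

\begin{lem}\label{sieve}
There are numbers $\mathfrak S_\gamma\asymp1$ such that, as $R\to\infty$, uniformly in $\gamma\equiv\gamma_0\pmod D$,
\[
\sigma_0(\gamma)=\mathfrak S_\gamma\frac{I+o(1)}{(\log R)^{k}},\qquad
\sigma_i(\gamma)=\mathfrak S_\gamma\frac{J_i+o(1)}{(\log R)^{k-1}}.
\]
\end{lem}

\begin{proof}
We use the Fourier method of \cite[\S4]{Po}. There is a Schwartz function $g$ with
\[
G(t)=\int g(\xi)\prod_{j=0}^ke^{-t_j(1+\mathrm i\xi_j)}\,d\xi .
\]
Put $s_j=(1+\mathrm i\xi_j)/\log R$, and define $s_j'$ from $\xi'$ in the same way. We read ``$p\mid F_0(\bx)$'' as $p\mid\bx$. If $\bx\equiv(1,0)\pmod D$, then no prime factor of $D$ divides any $F_j(\bx)$, by \eqref{D}. Hence
\[
\sigma_0(\gamma)=\iint g(\xi)g(\xi')\,D^{-2}\prod_{p\nmid D}E_p\;d\xi\,d\xi',\qquad
E_p=\frac1{p^2}\sum_{\bx\,(p)}\ \prod_{j:\,p\mid F_j(\bx)}(1-p^{-s_j})(1-p^{-s_j'}).
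\]
Everything converges absolutely because $\Re s_j=\Re s'_j>0$. By Lemma \ref{local},
\[
E_p=1-\sum_{j=1}^k\big(p^{-1-s_j}+p^{-1-s_j'}-p^{-1-s_j-s_j'}\big)+O(p^{-2}).
\]
Therefore
\begin{equation}\label{euler}
D^{-2}\prod_{p\nmid D}E_p=H(s,s')\prod_{j=1}^k\frac{\zeta(1+s_j+s_j')}{\zeta(1+s_j)\zeta(1+s_j')},
\end{equation}
where $H$ is an Euler product whose factors are $1+O(p^{-2})$, uniformly in $\gamma$ and in $\Re s_j,\Re s_j'\geq0$. So $H$ is bounded, and as $s,s'\to0$ it tends, uniformly in $\gamma$, to
\[
\mathfrak S_\gamma=\frac1{D^2}\Big(\frac D{\varphi(D)}\Big)^k\prod_{p\nmid D}\alpha_p\Big(1-\frac1p\Big)^{-k}.
\]
Here $\alpha_p$ is the proportion of vectors in $\mathbb F_p^2$ that are non-zero and are not zeros of $F_1\cdots F_k$. Lemma \ref{local} gives $\alpha_p\geq p^{-2}$ and $\alpha_p=1-k/p+O(p^{-2})$, so $\mathfrak S_\gamma\asymp1$.

After multiplication by $\log R$, the $j$th quotient in \eqref{euler} is $O((1+|\xi_j|)(1+|\xi_j'|))$, and it tends to
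\[
\frac{(1+\mathrm i\xi_j)(1+\mathrm i\xi_j')}{2+\mathrm i\xi_j+\mathrm i\xi_j'}
=\int_0^\infty(1+\mathrm i\xi_j)(1+\mathrm i\xi_j')e^{-t(2+\mathrm i\xi_j+\mathrm i\xi_j')}\,dt .
\]
By dominated convergence, $(\log R)^k\sigma_0(\gamma)/\mathfrak S_\gamma$ tends uniformly to the integral of $(\partial_1\cdots\partial_kG)^2$ over $t_0=0$, $t_1,\dots,t_k\geq0$. This integral is $I$.

For $\sigma_i$, the sum defining $E_p$ is restricted to $p\nmid F_i(\bx)$, and every local factor is divided by $1-1/p$. So the index $j=i$ disappears from \eqref{euler}, and the value of $H$ at the origin is again $\mathfrak S_\gamma$. The limit is now the integral of the square of $(\prod_{j\neq0,i}\partial_j)G$ over $t_0=t_i=0$, which is $J_i$.
\end{proof}

\section{Circle Method}

The goal of this section is the following statement, from which the results of the introduction follow quickly.

\begin{prop}\label{key}
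There is an absolute constant $C$ such that, if $k\geq e^{Cm}$ and \eqref{D} holds, then there is an address $\bw\equiv\be_1\gamma_0\pmod D$ for which at least $m$ of the numbers $\bw\br_i$ are prime.
\end{prop}

\subsection{Setup of the circle method}
Let $X$ be large, and put
\[
Q=X^{\eta},\qquad R=T=X^{\tau},\qquad N=TX^2 .
\]
The absolute constant $\eta\leq1/10$ is chosen in \S3.2. The letter $L$ stands for a power $X^{c\tau}$, where $c$ is absolute and may increase from line to line. Once $\eta$ is chosen, we take an absolute $\tau\leq1/100$ so small that every $L$ below satisfies
\begin{equation}\label{L}
L\leq Q^{1/10}.
\end{equation}
It is essential that $\tau$ does not depend on $k$. We call a quantity \emph{negligible} if it is $O_A(X^{-A})$ for every $A$.

Take $\FF$ from Lemma \ref{family}. Fix a smooth $\psi\geq0$ supported in $[1,2]^2$ with integral $1$. If $\gamma\in\FF$ and $\bx/X$ lies in this square, then $F_i(\bx)\asymp N$. Let $Y\asymp N$ exceed all these values. We shall compare
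\[
\mathcal R_0=\sum_{\gamma\in\FF}\sum_{\bx\in\ZZ^2}\psi\Big(\frac\bx X\Big)W_\gamma(\bx)
\quad\text{and}\quad
\mathcal R_i=\sum_{\gamma\in\FF}\sum_{\bx\in\ZZ^2}\psi\Big(\frac\bx X\Big)W_\gamma(\bx)\vartheta(F_{\gamma\br_i}(\bx)).
\]
In these sums $W_\gamma(\bx)\ll X^\epsilon$, by the divisor bound.

In the definition of $W_\gamma$ we have $d_0\leq R$ and $d_1\cdots d_k\leq R$. Expanding the square therefore gives
\begin{equation}\label{classes}
W_\gamma(\bx)=\sum_{\ell\leq DR^4}\ \sum_{\bx_0\,(\ell)}c_\gamma(\ell,\bx_0)\mathbf 1_{\bx\equiv\bx_0\,(\ell)},
\qquad\sum_{\ell,\bx_0}|c_\gamma(\ell,\bx_0)|\ll R^{13}.
\end{equation}
In particular
\begin{equation}\label{R0}
\mathcal R_0=X^2\sum_{\gamma\in\FF}\sigma_0(\gamma)+O(|\FF|LX).
\end{equation}

Until \S3.5 we fix $i$ and write $F_\gamma=f_\gamma-b_\gamma$ for $F_{\gamma\br_i}$. We drop the subscript when $\gamma$ is fixed. Put
\[
S_\gamma(\theta)=\sum_{\bx}\psi\Big(\frac\bx X\Big)W_\gamma(\bx)e(\theta F_\gamma(\bx)),\qquad
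S=\sum_{\gamma\in\FF}S_\gamma,\qquad P(\theta)=\sum_{n\leq Y}\vartheta(n)e(\theta n).
\]
Then $\mathcal R_i=\int_0^1S\overline P\,d\theta$. The major arcs $\mathfrak M\subset\RR/\ZZ$ are the disjoint intervals $|\theta-r/q|\leq Q/X^2$ with $q\leq Q$ and $(r,q)=1$. Their complement is $\mathfrak m$.

Let $\theta=r/q+\beta$ with $(r,q)=1$. Poisson summation modulo $q\ell$ gives
\begin{equation}\label{poisson}
\sum_{\bx\equiv\bx_0\,(\ell)}\psi\Big(\frac\bx X\Big)e(\theta F(\bx))
=\frac{X^2}{\ell^2}\sum_{\xi\in\ZZ^2}e_{q\ell}(\xi\cdot\bx_0)\,\SM(q,r,\xi)\,\JJ\Big(\beta,\frac{X\xi}{q\ell}\Big),
\end{equation}
where
\[
\SM(q,r,\xi)=\frac1{q^2}\sum_{\by\,(q)}e_q\big(rF(\bx_0+\ell\by)+\xi\cdot\by\big),\qquad
\JJ(\beta,u)=\int_{\RR^2}\psi(t)e\big(\beta F(Xt)-u\cdot t\big)dt .
\]
If $q=q'q''$ with coprime factors, then
\begin{equation}\label{crt}
\SM(q,r,\xi)=\SM(q',r\overline{q''},\xi\overline{q''})\,\SM(q'',r\overline{q'},\xi\overline{q'}).
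\end{equation}

\begin{lem}\label{gauss}
Let $(r,q)=1$ and $A>0$.
\begin{enumerate}
\item $\SM(q,r,\xi)\ll L/q$.
\item If $(q,2\ell b)=1$, then $\SM(q,r,\xi)=zq^{-1}e_q(-br+n\bar r)$. Here $|z|=1$, $n\in\ZZ$, neither depends on $r$, and $n=0$ if $\xi=0$.
\item $\JJ(\beta,u)\ll(1+N|\beta|)^{-1}$ and $\JJ(\beta,0)\ll_A(1+N|\beta|)^{-A}$.
\item $\JJ(\beta,u)\ll_A|u|^{-A}$ if $|u|/(1+N|\beta|)$ exceeds a large constant.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H$ be the Hessian matrix of $f$. Expanding the square shows that $q^2|\SM|^2$ is at most the number of solutions of $\ell^2H\by\equiv0\pmod q$. This number is at most $\det(\ell^2H)=\ell^4\Delta b^2$, which gives (1).

For (2), shift $\by$ to remove $\bx_0$, diagonalize $f$ modulo $q$, and complete the square. Each of the two Gauss sums depends on $r$ through the Jacobi symbol $(\frac rq)$, so their product does not depend on $r$.

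The Fourier transform of $e(\beta X^2f(t))$ has constant modulus $\asymp(N|\beta|)^{-1}$, and $\widehat\psi$ is integrable. This gives the first bound in (3). By \eqref{round}, the gradient of $\beta F(Xt)$ has size $\asymp N|\beta|$ on the support of $\psi$, and its second derivatives are $O(N|\beta|)$. The other two bounds follow by integration by parts.
\end{proof}

\subsection{Major Arc Analysis}
Fix $\gamma\in\FF$. On $\mathfrak M$ we have $N|\beta|\leq TQ\leq X^{1/4}$ and $X/(q\ell)\geq X^{1/2}$. So the terms $\xi\neq0$ in \eqref{poisson} are negligible, and up to a negligible error
\[
S_\gamma\Big(\frac rq+\beta\Big)=X^2\,\widehat W\Big(\frac rq\Big)\JJ(\beta,0),\qquad
\widehat W\Big(\frac rq\Big)=\int_{\widehat\ZZ^2}W_\gamma(\bx)e_q(rF(\bx))\,d\bx .
\]
By Lemma \ref{gauss}(3), we may extend the integral over $\beta$ to $\RR$ at negligible cost. The function
\[
\rho(y)=\int_\RR\JJ(\beta,0)e(-\beta y)\,d\beta
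\]
is the density of the image of $\psi(t)\,dt$ under $t\mapsto F(Xt)$. So $\rho\geq0$, $\int\rho=1$, and $\rho$ is supported in $[X,Y]$. Also $\rho'\ll N^{-2}$ by Lemma \ref{gauss}(3).

Primes in the support of $\rho$ exceed $Q$, so we may expand $e_q(-rp)$ in Dirichlet characters. For a primitive character $\chi$ of conductor $q_0$, put
\[
A_\chi(q)=\mathbf 1_{q_0\mid q}\sump_{r\,(q)}\widehat W\Big(\frac rq\Big)\frac1{\varphi(q)}\sump_{u\,(q)}\bar\chi(u)e_q(-ru),
\qquad Z_\chi=\sum_n\chi(n)\vartheta(n)\rho(n).
\]
Sums over $\chi$ will run over the primitive characters of conductor at most $Q$, including the trivial character $1$. Up to a negligible error,
\begin{equation}\label{majorformula}
\int_{\mathfrak M}S_\gamma\overline P\,d\theta=X^2\sum_\chi Z_\chi\sum_{q\leq Q}A_\chi(q).
\end{equation}

\begin{lem}\label{singular}
Uniformly in $\chi$ we have $\sum_{q>Q}|A_\chi(q)|\ll LQ^{-1/4}$. Moreover
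\[
\Big|\sum_{q\geq1}A_\chi(q)\Big|\leq\sum_{q\geq1}A_1(q)=\sigma_i(\gamma).
\]
\end{lem}

\begin{proof}
Write $q=q_0h$. The sum over $u$ vanishes unless $h$ is squarefree and coprime to $q_0$. In that case it is $\chi(-r)$ times a number of modulus $q_0^{1/2}$ which does not depend on $r$. By \eqref{classes}, it suffices to prove the first claim with $\widehat W(r/q)$ replaced by $\SM(q,r,0)$.

Write $q=q'q''$ with $(q',2\ell b)=1$ and $q''\mid(2\ell b)^\infty$, and factor $q_0$ and $h$ likewise. By \eqref{crt}, the sum of $\chi(r)\SM(q,r,0)$ over reduced residues $r$ splits into two factors. By Lemma \ref{gauss}(2), the factor at $q'$ is a Gauss sum divided by $q'$, so it has modulus at most $(q_0')^{1/2}/q'\leq1/h'$. By Lemma \ref{gauss}(1), the factor at $q''$ is $O(L)$. Thus the $q$th term is
\[
\ll\frac{Lq_0^{1/2}}{\varphi(q)h'}\ll\frac{Lq^{1/4}}{q_0^{1/2}(h')^2h''}.
\]
Multiplying by $(q/Q)^{1/4}$ and summing over $h$, we bound the tail by
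\[
LQ^{-1/4}\sum_{h'}(h')^{-3/2}\sum_{h''\mid(2\ell b)^\infty}(h'')^{-1/2}.
\]
The last sum is $O((\ell b)^\epsilon)$, which proves the first claim.

Let $M$ be a multiple of $q_0$. For $q\mid M$, we may take the average over $u$ in $A_\chi(q)$ modulo $M$. The factor $\mathbf 1_{q_0\mid q}$ can then be dropped, since that average vanishes when $q_0\nmid q$. The reduced fractions $r/q$ with $q\mid M$ are exactly the multiples of $1/M$. So orthogonality gives
\[
\sum_{q\mid M}A_\chi(q)=\frac M{\varphi(M)}\int W_\gamma(\bx)\,\bar\chi(F(\bx))\,\mathbf 1_{(F(\bx),M)=1}\,d\bx .
\]
Since $W_\gamma\geq0$, the modulus of the right side is largest for $\chi=1$. Now let $M\to\infty$.
\end{proof}

We quote the Landau--Page theorem and Gallagher's theorem \cite{Ga}, in the form given in \cite[Lemmas 4.1 and 4.3]{MV}.

\begin{lem}[Landau--Page, Gallagher]\label{gallagher}
There are absolute constants $c_1,c_2,c_3>0$ with the following properties. The $L$-functions of the primitive characters of conductor at most $Q$ have in total at most one real zero $\beta_0\geq1-c_1/\log Q$. Let $\varepsilon_\chi(n)$ be $1$ if $\chi=1$, be $-n^{\beta_0-1}$ if $\chi$ has this zero, and be $0$ otherwise. Put
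\[
\mathcal E_\chi=\max_K\,\big(|K|+Y/Q\big)^{-1}\Big|\sum_{n\in K}\big(\chi(n)\vartheta(n)-\varepsilon_\chi(n)\big)\Big|,
\]
where $K$ runs over the subintervals of $(0,Y]$ and $|K|$ is the length. If $\exp(\sqrt{\log Y})\leq Q\leq Y^{c_2}$, then
\[
\sum_\chi\mathcal E_\chi\ll\exp(-c_3\log Y/\log Q),
\]
with an absolute implied constant.
\end{lem}

Call $Q$ \emph{good} if $\beta_0$ does not exist, or if $1-\beta_0\geq c_1/(2\log Q)$. If $Q$ is not good, then $Q'=\exp\big(c_1/(2-2\beta_0)\big)$ exceeds $Q$, has the same exceptional zero, and is good. So there are arbitrarily large good $Q$. (A similar device is used in \cite{Mai}.) From now on $X$ tends to infinity through values for which $Q=X^\eta$ is good.

\begin{thm}\label{majorthm}
If the absolute constant $\eta$ is small enough, then for every $\gamma\in\FF$,
\[
\Re\int_{\mathfrak M}S_\gamma\overline P\,d\theta\geq X^2\Big(\tfrac12\sigma_i(\gamma)-O(LQ^{-1/4})\Big).
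\]
\end{thm}

\begin{proof}
Cover $(0,Y]$ by consecutive intervals $K$ of length $Y/Q$. Partial summation on each of them gives
\[
\Big|Z_\chi-\sum_n\varepsilon_\chi(n)\rho(n)\Big|\leq\frac{2Y}Q\,\mathcal E_\chi\sum_K\Big(\sup_K\rho+\int_K|\rho'|\Big)=(2+o(1))\,\mathcal E_\chi .
\]
We have $\sum_n\rho(n)=1+o(1)$. Since $Q$ is good, $n^{\beta_0-1}\leq e^{-c_1/(2\eta)}$ on the support of $\rho$. Also $\log Y/\log Q\geq1/\eta$. So Lemma \ref{gallagher} shows that, for a small absolute $\eta$ and large $X$,
\[
|Z_1-1|+\sum_{\chi\neq1}|Z_\chi|\leq\tfrac12 .
\]
Insert this and Lemma \ref{singular} into \eqref{majorformula}.
\end{proof}

\subsection{Minor Arc Analysis I}
This subsection and the next prove the following bound.

\begin{thm}\label{minorthm}
\[
\int_{\mathfrak m}|S(\theta)|^2d\theta\ll\frac{|\FF|^2X^4}{N}\Big(LQ^{-1/5}+X^\epsilon T^{1-\delta}\Big).
\]
\end{thm}

For $q\leq X$, let $\mathfrak m_q$ be the set of $\beta$ with $|\beta|\leq1/(qX)$, subject to $|\beta|>Q/X^2$ when $q\leq Q$. By Dirichlet's theorem the sets $r/q+\mathfrak m_q$ cover $\mathfrak m$. So the integral is at most
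\[
\sum_{\gamma,\gamma'\in\FF}\ \sum_{q\leq X}\ \sump_{r\,(q)}\int_{\mathfrak m_q}S_\gamma\Big(\frac rq+\beta\Big)\overline{S_{\gamma'}\Big(\frac rq+\beta\Big)}\,d\beta=\II^{(\neq)}+\II^{(=)}.
\]
The two terms collect the pairs with $b_\gamma\neq b_{\gamma'}$ and with $b_\gamma=b_{\gamma'}$.

\begin{lem}\label{offdiagonal}
$\II^{(\neq)}\ll|\FF|^2X^4N^{-1}LQ^{-1/5}$.
\end{lem}

\begin{proof}
Fix $\gamma,\gamma'$ with $b=b_\gamma\neq b'=b_{\gamma'}$. Expand both sums by \eqref{classes} and \eqref{poisson}, and mark the data of the second sum by a prime. In the present range $(1+N|\beta|)q\ell/X\leq2T\ell$. By Lemma \ref{gauss}(4), the terms with $|\xi|>X^\tau T\ell$ are negligible in total, and the same holds for $\xi'$. So, at the cost of a factor $L$, we may fix the two residue classes and $\xi,\xi'$. The numerator $r$ then occurs only in
\[
\mathcal K(q)=\sump_{r\,(q)}\SM(q,r,\xi)\overline{\SM'(q,r,\xi')}.
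\]

Let $E=2\ell\ell'bb'|b-b'|$, so that $0<E\ll L$. Write $q=q_1q_2$ with $(q_1,E)=1$ and $q_2\mid E^\infty$, and factor $\mathcal K(q)$ by \eqref{crt}. By Lemma \ref{gauss}(2), the factor at $q_1$ has the modulus of $q_1^{-2}$ times a Kloosterman sum. In this sum the coefficient of $r$ is $(b'-b)\overline{q_2}$, which is a unit. By Weil's bound \cite[Corollary 11.12]{IK} the sum is $O(q_1^{3/4})$. The factor at $q_2$ is $O(L/q_2)$ by Lemma \ref{gauss}(1). Hence $\mathcal K(q)\ll Lq_1^{-5/4}q_2^{-1}$, and so
\begin{equation}\label{Ksum}
\sum_{q\geq1}q^{1/5}|\mathcal K(q)|\ll L .
\end{equation}

By Lemma \ref{gauss}(3), the integral of $|\JJ\JJ'|$ over $\mathfrak m_q$ is $O(1/N)$ for all $q$, and it is $O(1/(NQ))$ for $q\leq Q$. In both ranges it is $O(N^{-1}(q/Q)^{1/5})$. The lemma follows from \eqref{Ksum}.
\end{proof}

\subsection{Minor Arc Analysis II}
For pairs with the same shift we cannot afford a factor $L$, so we count solutions directly.

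\begin{lem}\label{diagonal}
$\II^{(=)}\ll|\FF|X^{2+\epsilon}$.
\end{lem}

\begin{proof}
If $\theta$ lies in the arcs about both $r/q$ and $r'/q'$, then $|rq'-r'q|\leq2$. A vector in the plane is determined by its determinants with two independent vectors, so each $\theta$ lies in $O(1)$ arcs. By Parseval's identity,
\[
\II^{(=)}\ll\sum_b\int_0^1\Big|\sum_{\gamma:\,b_\gamma=b}S_\gamma(\theta)\Big|^2d\theta
\ll X^\epsilon\sum_{\gamma\in\FF}\ \sum_{\bx\in[X,2X]^2\cap\ZZ^2}\nu\big(b_\gamma,f_\gamma(\bx)\big).
\]
Here $\nu(b,n)$ is the number of $(\gamma',\bx')\in\FF\times\ZZ^2$ with $b_{\gamma'}=b$ and $f_{\gamma'}(\bx')=n$.

We claim that $\nu(b,n)\ll n^\epsilon(n,b^2)^{1/2}$. Fix the gcd $g$ of the entries of $\bx'$, and put $n'=n/g^2$. The primitive vector $\bx'/g$ gives a proper equivalence of $f_{\gamma'}$ with a form $n'x^2+Bxy+Cy^2$, where
\[
0\leq B<2n',\qquad B^2\equiv-\Delta b^2\pmod{4n'}.
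\]
There are $O(n^\epsilon(n,b^2)^{1/2})$ choices of $g$ and $B$, and each determines the class of $f_{\gamma'}$. A substitution between two forms satisfying \eqref{round} has bounded entries, so a class contains $O(1)$ of our forms. Given the form, $g$ and $B$, the vector $\bx'$ is determined up to one of at most six automorphs. The form and $b$ determine $\gamma'\br_i$, which leaves $O(1)$ choices of $\gamma'$ by Lemma \ref{family}. This proves the claim.

Next, the congruence $f_\gamma(\bx)\equiv0\pmod h$ has $O(h^{3/2+\epsilon})$ solutions. Since the content is bounded, it suffices to check this for a primitive form. Modulo $p^j$ we may then assume that the coefficient of $x^2$ is a unit, and completing the square leaves $O(p^{j/2})$ values of $x$ for each $y$. As $b_\gamma^2\leq X$, we conclude that
\[
\sum_{\bx\in[X,2X]^2\cap\ZZ^2}(f_\gamma(\bx),b_\gamma^2)^{1/2}\ll\sum_{h\mid b_\gamma^2}h^{1/2}\,\frac{X^2}{h^2}\,h^{3/2+\epsilon}\ll X^{2+\epsilon}.\qedhere
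\]
\end{proof}

Since $|\FF|\gg T^\delta$ and $N=TX^2$, Theorem \ref{minorthm} follows from Lemmas \ref{offdiagonal} and \ref{diagonal}.

\subsection{Proofs of Theorems \ref{mainthm} and \ref{proportion}}

\begin{proof}[Proof of Proposition \ref{key}]
We have $\int_0^1|P|^2\ll N\log N$. By the Cauchy--Schwarz inequality, Theorem \ref{minorthm}, \eqref{L} and $\delta>1$, the minor arcs contribute $O(|\FF|X^{2-c})$ to $\mathcal R_i$, for some $c>0$. Put
\[
\Sigma=X^2(\log R)^{1-k}\sum_{\gamma\in\FF}\mathfrak S_\gamma\asymp|\FF|X^2(\log R)^{1-k}.
\]
Theorem \ref{majorthm}, Lemma \ref{sieve} and \eqref{R0} give
\[
\mathcal R_i\geq\big(\tfrac12J_i+o(1)\big)\Sigma,\qquad \mathcal R_0\log R=(I+o(1))\Sigma .
\]
For large $X$ we have $\log Y\leq3\log X=(3/\tau)\log R$. Therefore
\begin{equation}\label{final}
\sum_{\gamma\in\FF}\sum_\bx\psi\Big(\frac\bx X\Big)W_\gamma(\bx)\Big(\sum_{i=1}^k\vartheta(F_{\gamma\br_i}(\bx))-m\log Y\Big)
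\geq\Big(\frac12\sum_{i=1}^kJ_i-\frac{3m}\tau I+o(1)\Big)\Sigma .
\end{equation}
As $\tau$ is absolute, \eqref{maynard} shows that the right side is $\gg\Sigma$ once $k\geq e^{Cm}$, with $C$ absolute.

By \eqref{gcd}, the pairs $\bx$ that are not coprime contribute $O(|\FF|X^{2+\epsilon}R^{-1/2})=o(\Sigma)$ to \eqref{final}. So there is a positive term in which $\bx$ is a coprime pair. For this term, at least $m$ of the numbers $F_{\gamma\br_i}(\bx)=\bw(\bx)\gamma\br_i$ are prime. We have $\bx\equiv(1,0)\pmod D$, and $D$ is even. By Lemma \ref{forms}(3), $\bw=\bw(\bx)\gamma$ is an address, and $\bw\equiv\be_1\gamma_0\pmod D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $\Pi$ be an integer polynomial that does not vanish identically on $V$. It suffices to find an address $\bw$ that gives $m$ primes and has $\Pi(\bw)\neq0$.

Let $D_0$ be the product of the primes named in \eqref{D}. By admissibility, there is an address at which all $k$ curvatures are coprime to $D_0$. Its orbit under the principal congruence subgroup of $\Aa$ of level $D_0$ is Zariski dense in $V$. So this orbit contains some $\bw_0=\be_1\gamma_0$ with $\Pi(\bw_0)\prod_i\bw_0\br_i\neq0$. Let $p$ be a prime that does not divide this integer, and put $D=pD_0$. Then \eqref{D} holds, and Proposition \ref{key} gives an address $\bw\equiv\bw_0\pmod D$ with at least $m$ prime curvatures. We have $\Pi(\bw)\equiv\Pi(\bw_0)\not\equiv0\pmod p$.
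\end{proof}

\begin{proof}[Proof of Theorem \ref{proportion}]
We count as in \cite{May}. Let $k=\lceil e^{Cm}\rceil$, and suppose that $n$ roots with odd first entry are given. Some $s\gg_mn$ of them are congruent modulo every prime $p\leq k+1$. By Lemma \ref{admissible}, any $k$ of these are admissible.

If a finite union of sets is Zariski dense in the irreducible variety $V$, then so is one of the sets. So, by Theorem \ref{mainthm}, each of the $\binom sk$ subsets of size $k$ contains an $m$-element subset that satisfies the conclusion of Conjecture \ref{conj}. For large $n$, the number of $m$-element subsets obtained is at least
\[
\binom sk\Big/\binom{s-m}{k-m}\gg_mn^m.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{sym}]
Since $\mathcal P$ is primitive, it has a configuration whose first circle has odd curvature. The images of its root under the level $2$ subgroup of $\Aa$ form an infinite set of roots of $\mathcal P$ with odd first entry. By Theorem \ref{proportion}, some $m$ of them, say $\br_1,\dots,\br_m$, are simultaneously prime on a Zariski dense set of addresses. Infinitely many of these addresses avoid the hyperplanes $\bw\br_i=\bw\br_j$. Take $g_i$ to be the symmetry that carries the configuration of $\br_1$ to that of $\br_i$.
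\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} J. Bourgain. Integral Apollonian circle packings and prime curvatures. \emph{J. Anal. Math.}, 118:221--249, 2012.

\bibitem{BGS} J. Bourgain, A. Gamburd, and P. Sarnak. Affine linear sieve, expanders, and sum-product. \emph{Invent. Math.}, 179:559--644, 2010.

\bibitem{BK} J. Bourgain and A. Kontorovich. On the local-global conjecture for integral Apollonian gaskets. \emph{Invent. Math.}, 196:589--650, 2014.

\bibitem{CHL} A. Castillo, C. Hall, R. Lemke Oliver, P. Pollack, and L. Thompson. Bounded gaps between primes in number fields and function fields. \emph{Proc. Amer. Math. Soc.}, 143:2841--2856, 2015.

\bibitem{FFH} H. Friedlander, E. Fuchs, P. Harris, C. Hsu, J. Rickards, K. Sanden, D. Schindler, and K. Stange. Prime and thickened prime components in Apollonian circle packings. arXiv:2410.00177.

\bibitem{Fu} E. Fuchs. Strong approximation in the Apollonian group. \emph{J. Number Theory}, 131:2282--2302, 2011.

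\bibitem{FSZ} E. Fuchs, K. Stange, and X. Zhang. Local-global principles in circle packings. \emph{Compos. Math.}, 155:1118--1170, 2019.

\bibitem{Ga} P. X. Gallagher. A large sieve density estimate near $\sigma=1$. \emph{Invent. Math.}, 11:329--339, 1970.

\bibitem{GLMWY} R. Graham, J. Lagarias, C. Mallows, A. Wilks, and C. Yan. Apollonian circle packings: number theory. \emph{J. Number Theory}, 100:1--45, 2003.

\bibitem{GM} G. Guettler and C. Mallows. A generalization of Apollonian packing of circles. \emph{J. Comb.}, 1:1--27, 2010.

\bibitem{HKRS} S. Haag, C. Kertzer, J. Rickards, and K. Stange. The local-global conjecture for Apollonian circle packings is false. \emph{Ann. of Math.}, 200:749--770, 2024.

\bibitem{Iw} H. Iwaniec. Primes of the type $\varphi(x,y)+A$ where $\varphi$ is a quadratic form. \emph{Acta Arith.}, 21:203--234, 1972.

\bibitem{IK} H. Iwaniec and E. Kowalski. \emph{Analytic number theory}. Amer. Math. Soc., 2004.

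\bibitem{KO} A. Kontorovich and H. Oh. Apollonian circle packings and closed horospheres on hyperbolic 3-manifolds. \emph{J. Amer. Math. Soc.}, 24:603--648, 2011.

\bibitem{La} D. G. Larman. On the Besicovitch dimension of the residual set of arbitrarily packed disks in the plane. \emph{J. London Math. Soc.}, 42:292--302, 1967.

\bibitem{Mai} H. Maier. Chains of large gaps between consecutive primes. \emph{Adv. Math.}, 39:257--269, 1981.

\bibitem{May} J. Maynard. Small gaps between primes. \emph{Ann. of Math.}, 181:383--413, 2015.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan. The exceptional set in Goldbach's problem. \emph{Acta Arith.}, 27:353--370, 1975.

\bibitem{OS} H. Oh and N. Shah. The asymptotic distribution of circles in the orbits of Kleinian groups. \emph{Invent. Math.}, 187:1--35, 2012.

\bibitem{Po} D. H. J. Polymath. Variants of the Selberg sieve, and bounded intervals containing many primes. \emph{Res. Math. Sci.}, 1:12, 2014.

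\bibitem{Sa} P. Sarnak. Letter to J. Lagarias about integral Apollonian packings, June 2007.

\bibitem{Zh} X. Zhang. On the local-global principle for integral Apollonian 3-circle packings. \emph{J. Reine Angew. Math.}, 737:71--110, 2018. arXiv:1312.4650.

\end{thebibliography}

\end{document}
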